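\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,euscript,booktabs}
\usepackage[margin=32mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\scrA}{\EuScript{A}}
\newcommand{\scrB}{\EuScript{B}}
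\newcommand{\scrC}{\EuScript{C}}
\newcommand{\scrD}{\EuScript{D}}
\newcommand{\scrH}{\EuScript{H}}
\newcommand{\scrO}{\EuScript{O}}
\newcommand{\scrT}{\EuScript{T}}
\newcommand{\scrU}{\EuScript{U}}
\newcommand{\scrV}{\EuScript{V}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title{Exotic Spherical Objects on Crepant Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that the classification of spherical objects and t-structures, known for Kleinian singularities and $3$-fold flops, does not extend to crepant resolutions of Gorenstein $3$-fold singularities. It fails already in the McKay correspondence, for a subgroup of $\mathrm{SL}(3,\bC)$ of order $36$, and it also fails for an isolated singularity. In these examples the stability manifold of the null category has infinitely many connected components, and some objects with no negative Ext groups lie in the heart of no bounded t-structure. For the quotient singularities, we construct a spherical module that no derived equivalence whatsoever takes to a simple module. There are consequences for autoequivalences, tilting complexes and the completion of semibricks.
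\end{abstract}
\maketitle

\section{Introduction}

The simple modules of a noncommutative resolution are the basic source of spherical objects on a crepant resolution, and mutation produces many more. In the best understood cases there are no others. The stability manifold is then connected, and the relevant autoequivalences are generated by wall crossing.

For Kleinian singularities, results of this kind were proved in \cite{IUU, BDL}. Hara and Wemyss \cite{HW1} proved them for the null category of every Gorenstein terminal $3$-fold flopping contraction, as consequences of a classification of all objects with no negative Exts. In their survey \cite{HW2} they raise the problem of when such behaviour should be expected. The natural next case is a crepant resolution of an arbitrary Gorenstein $3$-fold singularity, and in particular of $\bC^3/G$. There is by now a good theory of the part that is reached by mutation \cite{BM, HH, NV}, and the question is whether anything lies outside it.

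We show that something does. Each of the main conclusions of \cite{HW1} fails in this generality, and does so in small and explicit examples.

\subsection{Motivation and Setting}\label{sec: setting}
Let $(R,\mathfrak m)$ be a complete local Gorenstein $3$-fold, and $f\colon X\to\Spec R$ a projective crepant resolution. Consider the $3$-CY categories
\[
\scrD=\{a\in\Db(\coh X)\mid \operatorname{Supp}a\subseteq f^{-1}(\mathfrak m)\},
\qquad
\scrC=\{a\in\scrD\mid \mathbf{R}f_*a=0\}.
\]
If the singularity is isolated then the support condition on $\scrC$ is automatic, so $\scrC$ is the null category of \cite{HW1}. An object $E$ is \emph{spherical} if $\RHom(E,E)\cong\bC\oplus\bC[-3]$, in which case it defines a twist autoequivalence $T_E$ \cite{ST}.

Write $\mu_3\subset\mathrm{SL}(3,\bC)$ for the scalar matrices. We work in the following settings.
\begin{enumerate}
\item (tetrahedral) $R=\bC[[x,y,z]]^G$, where $G=\Gamma\times\mu_3$ and $\Gamma\subset\mathrm{SO}(3)$ is the rotation group of a tetrahedron. The resolution $X$ is the $G$-Hilbert scheme.
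\item (icosahedral) The same, where $\Gamma$ is the rotation group of an icosahedron.
\item (isolated) $R$ is the ring of invariants of
\[
\bC[[x_1,x_2,x_3,x_4,t]]\big/(x_1x_4-x_2x_3,\ \ t^2+x_1^4-x_2^2-x_3^2-x_4^2)
\]
under $x_i\mapsto -x_i$, $t\mapsto t$. This is an isolated singularity, and $X$ is constructed in \S\ref{sec: isolated}.
\end{enumerate}
In each case $X$ is derived equivalent to a module-finite $R$-algebra $\Lambda$. This gives both $\scrC$ and $\scrD$ a standard heart $\scrH$ of finite length, and so a principal component $\Stab^\circ$ of the stability manifold.

\subsection{Main Results}
For flops, $\Stab\scrC$ is connected. The following gives, to our knowledge, the first crepant resolutions of a local singularity whose stability manifold is disconnected.

\begin{thm}[\ref{thm: stab}]\label{intro: stab}
In each of the settings \textnormal{(1)--(3)} there is a spherical object $E$ in the standard heart of $\scrC$ such that the components $T_E^n(\Stab^\circ\scrC)$, with $n\in\bZ$, are pairwise distinct. The same is true for $\scrD$.
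\end{thm}

Call a heart \emph{reachable} if it is obtained from $\scrH$ by finitely many shifts and tilts, passing only through hearts of finite length. All hearts produced by mutation functors are reachable. For flops, every spherical object is simple in such a heart.

\begin{thm}[\ref{thm: stab}, \ref{thm: never simple}]\label{intro: simple}
In each of the settings \textnormal{(1)--(3)}, the spherical object $E$ is not simple in any reachable heart. In the settings \textnormal{(1)} and \textnormal{(2)}, there is no tilting complex $T$ over $\Lambda$ for which $\RHom_\Lambda(T,E)$ is a simple $\End_\Lambda(T)$-module.
\end{thm}

The second statement shows that the classification cannot be repaired by enlarging the supply of derived equivalences. The result on which \cite{HW1} is built fails in a similarly strong way.

\begin{thm}[\ref{thm: no heart}]\label{intro: heart}
In each of the settings \textnormal{(1)--(3)} there is an object $a\in\scrC$, with $\Hom(a,a[i])=0$ for all $i<0$, which lies in the heart of no bounded t-structure on $\scrC$ or on $\scrD$.
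\end{thm}

The proof of \ref{intro: stab} uses a symmetry that fixes every simple module but moves $E$. This mechanism is not ours. Dugas \cite{D} introduced it to construct algebras that are not silting connected. Nordskova \cite{N} applied such a symmetry to stability conditions on a quintic $3$-fold, using an involution that exchanges two lines, and Ouchi--Yoshida \cite{OY} developed versions with Galois actions and semilinear autoequivalences. See also \cite{CHS} for related phenomena in Fukaya categories of surfaces.

The difficulty here is to find such a symmetry at all. Lines on a quintic are all homologous, whereas locally the Grothendieck group sees much more: the curves in a flopping contraction, for instance, are linearly independent. Our observation is that two \emph{equivariant structures on the same sheaf} can have the same class, when the fixed points that distinguish them are joined by a fixed curve. The second half of \ref{intro: simple} requires a different idea, since an arbitrary tilting complex need not respect the symmetry. It is proved by localising along a curve of $A_1$ singularities, where the category becomes $2$-CY.

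\subsection{Geometric and Algebraic Corollaries}
For flops, the Fourier--Mukai autoequivalences that commute with $\mathbf{R}f_*$ act on $\scrC$ through mutation functors, and every semibrick in $\scrC$ is part of a simple minded collection \cite{HW1}. Neither statement survives.

\begin{cor}[\ref{cor: last}]
In each of the settings \textnormal{(1)--(3)}, the following hold.
\begin{enumerate}
\item The twist $T_E$ commutes with $\mathbf{R}f_*$, but no non-zero power of $T_E$ is a composition of equivalences given by two-term tilting complexes, their inverses, and shifts.
\item There is a semibrick in $\scrC$, consisting of two spherical modules, that is contained in no simple minded collection.
\end{enumerate}
\end{cor}

These results are negative, and we do not obtain a replacement classification. The cases that remain open are discussed in \S\ref{sec: remarks}.

\subsection*{Conventions}
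We work over $\bC$, but equivalences called $\gamma$ are only semilinear. A heart always means the heart of a bounded t-structure, and $\chi(-,-)$ is the Euler form. Stability conditions are locally finite; imposing the support property changes nothing below.

\section{Preliminaries}\label{sec: prelim}

This section isolates two general obstructions. Everything afterwards consists of constructing objects to which they apply, with the exception of \S\ref{sec: never simple}.

\subsection{Standard Hearts}
Suppose that $X$ has a tilting object with $\scrO_X$ as a summand. Let $\Lambda$ be its endomorphism ring, and $e_0$ the idempotent corresponding to $\scrO_X$. Then $\scrD$ is identified with the bounded complexes of $\Lambda$-modules with finite length cohomology, and $\scrC$ with those whose cohomology is also killed by $e_0$.

Throughout, $\scrT$ denotes either $\scrC$ or $\scrD$, and $\scrH$ the modules in $\scrT$. The group $K_0(\scrT)$ is free on the simples of $\scrH$, so $K_0(\scrC)\subseteq K_0(\scrD)$. The stability conditions with heart $\scrH$ form a connected set, and $\Stab^\circ\scrT$ is the component containing it.

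If $E\in\scrC$ is spherical, then $T_E$ preserves $\scrT$ and $T_E(E)\cong E[-2]$. For each $a\in\scrT$ there is a triangle
\begin{equation}
T_E^{-1}(a)\to a\to\RHom(a,E)^*\otimes E\to.\label{eqn: twist}
\end{equation}

\subsection{Invisible Symmetries}

\begin{dfn}
An \emph{invisible symmetry} is an exact autoequivalence $\gamma$ of $\scrD$, not necessarily $\bC$-linear, which preserves the standard heart and acts trivially on $K_0(\scrD)$.
\end{dfn}

Such a $\gamma$ fixes each simple module, and so preserves $\scrC$. Part (1) of the following is a form of Dugas' observation \cite[\S2]{D}, and part (2) is the argument of \cite{N}.

\begin{lem}\label{lem: fixed}
Let $\gamma$ be an invisible symmetry.
\begin{enumerate}
\item $\gamma$ preserves every reachable heart in $\scrT$, and fixes each of its simples.
\item $\gamma$ fixes every point of $\Stab^\circ\scrT$.
\end{enumerate}
\end{lem}
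\begin{proof}
(1) Suppose that $\gamma$ preserves a heart $\scrA$, and that the tilt $\scrB=\langle\EuScript{F}[1],\EuScript{G}\rangle$ at a torsion pair $(\EuScript{G},\EuScript{F})$ in $\scrA$ has finite length. Let $\theta\colon K_0(\scrT)\to\bZ$ be the length function of $\scrB$. It is positive on non-zero objects of $\EuScript{G}$, and negative on non-zero objects of $\EuScript{F}$. Hence $\EuScript{G}$ consists precisely of those objects of $\scrA$ all of whose non-zero quotients have $\theta>0$. Since $\gamma$ preserves $\scrA$ and $\theta$, it preserves $\EuScript{G}$, and thus $\scrB$. By induction $\gamma$ preserves every reachable heart. It then permutes the simples, and these have distinct classes.

\noindent
(2) The equivalence $\gamma$ induces a homeomorphism of $\Stab\scrT$ that does not change central charges. Its fixed locus is closed since $\Stab\scrT$ is Hausdorff, and is open since the central charge map is locally injective \cite[1.2]{B}. The fixed locus contains the stability conditions with heart $\scrH$.
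\end{proof}

Unlike in \cite{N}, the objects $E$ and $\gamma E$ below are not assumed to be orthogonal. In the settings (1) and (2) they will not be.

\begin{prop}\label{prop: criterion}
Let $\gamma$ be an invisible symmetry, and let $E\in\scrC$ be a spherical module with $\gamma E\not\cong E$. Then the following hold.
\begin{enumerate}
\item $E$ is not simple in any reachable heart.
\item For $n>0$, the heart $T_E^n(\scrH)$ is not reachable.
\item The components $T_E^n(\Stab^\circ\scrT)$, with $n\in\bZ$, are pairwise distinct.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) is immediate from \ref{lem: fixed}(1). By \ref{lem: fixed}, both (2) and (3) follow once we show that $\gamma$ does not preserve $T_E^n(\scrH)$ for any $n>0$.

Suppose that it does, and set $E'=\gamma E$. The heart $T_E^n(\scrH)$ contains $E[-2n]$, and so it contains $E'[-2n]$. Thus $T_E^{-n}(E')\in\scrH[2n]$, and every morphism $T_E^{-n}(E')\to E'$ is zero. But iterating \eqref{eqn: twist} gives such a morphism whose cone $c$ is an iterated extension of shifts of $E$. Hence $E'$ is a summand of $c$.

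Since $\End(E)=\bC$ and $\Ext^1(E,E)=0$, the subcategory $\add E$ of $\scrH$ is closed under kernels, cokernels and extensions. It therefore contains the cohomology of $c$. This forces $E'\cong E$, a contradiction.
\end{proof}

\subsection{Families}
Say that objects $B_p\in\scrC$, indexed by the closed points of a smooth connected curve $\Delta$, form a \emph{family} if for each $g\in\scrD$ the complexes $\RHom(g,B_p)$ are the derived fibres of a perfect complex on $\Delta$.

\begin{lem}\label{lem: family}
Let $(B_p)$ be a family, and suppose that $\chi(g,B_p)\neq0$ for some $g\in\scrC$. Then for all $p,q\in\Delta$, the object $B_p\oplus B_q[4]$ lies in no heart in $\scrT$.
\end{lem}
\begin{proof}
Suppose that $B_p$ and $B_q[4]$ both belong to a heart $\scrA$. Since $\scrA$ generates $K_0(\scrT)$, there is $g\in\scrA$ with $\chi(g,B_p)\neq0$. The associated perfect complex has non-zero cohomology at the generic point of $\Delta$, say in degree $i$. By semicontinuity both $\Hom(g,B_p[i])$ and $\Hom(g,B_q[i])$ are non-zero. As $\scrT$ is $3$-CY, morphisms between objects of $\scrA$ exist only in degrees $0,\hdots,3$. So both $i$ and $i-4$ lie in this range, which is absurd.
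\end{proof}

\section{Quotient Singularities}\label{sec: quotient}

This section treats the settings (1) and (2) together. Set $P=\bC[[x,y,z]]$, let $G$ act by its defining matrices on the span $W$ of $x,y,z$, and set $\Lambda=P\rtimes G$. By \cite{BKR}, the tautological bundle on $X$ is tilting with endomorphism ring $\Lambda$. The simple $\Lambda$-modules are the irreducible representations of $G$, and a finite length module lies in $\scrC$ if and only if it has no $G$-invariants.

\subsection{The Symmetry}
Let $V\cong(\bZ/2)^2$ be the group of diagonal matrices in $\mathrm{SO}(3)$. In the setting (1), take $\Gamma$ to be generated by $V$ and a cyclic permutation $c$ of the coordinates. In the setting (2), take the icosahedron whose vertices are the cyclic permutations of $(0,\pm1,\pm\varphi)$, where $\varphi=(1+\sqrt5)/2$. In both cases, the stabiliser in $G$ of the $z$-axis is
\[
H=V\times\mu_3.
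\]
Write $\varepsilon_x,\varepsilon_y,\varepsilon_z$ for the characters by which $V$ acts on $x,y,z$, extended trivially to $\mu_3$.

In the setting (1), let $\tau$ be complex conjugation. In the setting (2), let $\tau$ be any automorphism of the field $\bC$ with $\tau(\sqrt5)=-\sqrt5$. Define a ring automorphism of $P$ by
\[
\gamma\Big(\sum a_{ijk}\,x^iy^jz^k\Big)=\sum\tau(a_{ijk})\,y^ix^jz^k.
\]

\begin{lem}\label{lem: symmetry}
The automorphism $\gamma$ normalises $G$, and induces an invisible symmetry.
\end{lem}
\begin{proof}
Conjugation by $\gamma$ sends a matrix $g$ to $s\,\tau(g)\,s$, where $s$ exchanges the first two coordinates. This preserves $\mu_3$ and the tetrahedral group. In the setting (2) we have $\tau(\varphi)=-1/\varphi$, so applying $\tau$ and then $s$ carries the set of vertices to itself, scaled by $1/\varphi$. Hence the icosahedral group is preserved too.

Thus $\gamma$ extends to a ring automorphism of $\Lambda$, and twisting modules by it gives an autoequivalence that preserves $\scrH$. It replaces a character $\psi$ of $G$ by $g\mapsto\tau(\psi(\gamma^{-1}g\gamma))$. This fixes the characters of $\mu_3$, so it remains to consider those of $\Gamma$.

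The tetrahedral group has irreducible representations of dimensions $1,1,1,3$. The first three are fixed, since $\gamma^{-1}c\gamma=c^{-1}$ and $\tau$ inverts cube roots of unity. The icosahedral group has irreducible representations of dimensions $1,3,3,4,5$. One of those of dimension three is $W$, which is fixed since $\gamma(W)=W$. In both cases, all the remaining ones are then fixed for reasons of dimension.
\end{proof}

\subsection{The Spherical Module}
For a line $\ell$ through the origin, with ideal $I_\ell$, set
\[
M_\ell=P/(I_\ell+(x,y,z)^3).
\]
This is graded, and its $\mu_3$-action records the degree modulo three.

\begin{lem}\label{lem: orthogonal}
If $\ell\neq\ell'$, then $\RHom_P(M_\ell,M_{\ell'})^{\mu_3}=0$.
\end{lem}
\begin{proof}
After a linear change of coordinates, $M_\ell=P/(x,y,z^3)$ and $M_{\ell'}=P/(x^3,y,z)$. By the K\"unneth formula, the total Ext group is
\[
\Ext^*_{\bC[x]}(\bC,\bC[x]/x^3)\otimes\Ext^*_{\bC[y]}(\bC,\bC)\otimes\Ext^*_{\bC[z]}(\bC[z]/z^3,\bC).
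\]
The three factors live in internal degrees $\{2,-1\}$, $\{0,-1\}$ and $\{0,-3\}$ respectively. No resulting total degree is divisible by three.
\end{proof}

Now let $M=P/(x,y,z^3)$, and define the $\Lambda$-modules
\[
E=\Ind_H^G(M\otimes\varepsilon_x),\qquad E'=\Ind_H^G(M\otimes\varepsilon_y).
\]

\begin{prop}\label{prop: quotient E}
The module $E$ lies in $\scrC$ and is spherical. Furthermore $\gamma E\cong E'$, and $\Hom(E,E')=0=\Hom(E',E)$.
\end{prop}
\begin{proof}
The $\mu_3$-invariant part of $M\otimes\varepsilon_x$ is $\varepsilon_x$, so $E^G=(M\otimes\varepsilon_x)^H=0$ and $E\in\scrC$. The automorphism $\gamma$ normalises $H$, preserves the ideal $(x,y,z^3)$, and exchanges $\varepsilon_x$ with $\varepsilon_y$. Hence $\gamma E\cong E'$.

As modules over $P\rtimes\mu_3$, both $E$ and $E'$ are the direct sum of the $M_\ell$, where $\ell$ runs once through the orbit of the $z$-axis. So by Frobenius reciprocity and \ref{lem: orthogonal},
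\[
\RHom(E,E)\cong\RHom_P(M,M)^H,\qquad
\RHom(E,E')\cong(\RHom_P(M,M)\otimes\varepsilon_z)^H,
\]
and $\RHom(E',E)$ is also given by the second formula. The Koszul complex shows that $\Ext^*_P(M,M)\cong M\otimes\bigwedge^*\langle\xi,\eta,\zeta\rangle$, where $\xi,\eta,\zeta$ are dual to $x,y,z^3$. The $\mu_3$-invariant part is as follows.
\[
\begin{array}{lll}
\toprule
&\text{basis}&\text{characters of }V\\
\midrule
\Ext^0&1&1\\
\Ext^1&z\xi,\ \ z\eta,\ \ \zeta&\varepsilon_y,\ \varepsilon_x,\ \varepsilon_z\\
\Ext^2&z\xi\zeta,\ \ z\eta\zeta,\ \ z^2\xi\eta&\varepsilon_x,\ \varepsilon_y,\ \varepsilon_z\\
\Ext^3&z^2\xi\eta\zeta&1\\
\bottomrule
\end{array}
\]
The trivial character appears exactly in degrees $0$ and $3$, and $\varepsilon_z$ exactly in degrees $1$ and~$2$.
\end{proof}

\subsection{Arbitrary Derived Equivalences}\label{sec: never simple}
By \ref{lem: symmetry} and \ref{prop: quotient E}, the modules $E$ and $E'$ have the same class. We next show that twice this class is realised by a module that moves along the $z$-axis, and deduce that $E$ can never become simple.

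Let $\q=(x,y)\subset P$ and $\p=\q\cap R$. Consider the $\Lambda$-modules
\[
N=\Ind_H^G(P/\q\otimes\varepsilon_x),\qquad N^0=\Ind_H^G(P/\q).
\]
Write $\scrD_\p$ for the bounded complexes of $\Lambda_\p$-modules with finite length cohomology. Since $\p$ has height two, $\scrD_\p$ is $2$-CY with respect to Matlis duality over $R_\p$ \cite[\S3]{IR}. Let $\chi_\p$ denote the alternating sum of the $R_\p$-lengths of Ext groups.

\begin{lem}\label{lem: generic point}
With notation as above, the following hold.
\begin{enumerate}
\item The simple $\Lambda_\p$-modules are $N_\p$ and $N^0_\p$, and $\Ext^1(N_\p,N^0_\p)\neq0$.
\item If $\lambda\colon K_0(\scrD_\p)\to\bZ$ is defined by $\lambda(N_\p)=1$ and $\lambda(N^0_\p)=-1$, then $\chi_\p(a,b)=2\lambda(a)\lambda(b)$ for all $a,b\in\scrD_\p$.
\item If $Q$ is a perfect complex of $\Lambda$-modules, then $\chi_\p(Q_\p,N_\p)=2\chi(Q,E)$.
\end{enumerate}
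\end{lem}
\begin{proof}
The primes of $P$ above $\p$ form the orbit of $\q$, which has stabiliser $H$. Thus induction identifies finite length modules over $P_\q\rtimes H$ with those over $\Lambda_\p$. The group $H$ acts on the residue field $\bC((z))$ of $\q$ through $\mu_6$, with kernel generated by $\iota=\diag(-1,-1,1)$. The fixed field $\kappa=\bC((z^6))$ is the residue field of $\p$.

Since $H\cong\langle\iota\rangle\times\mu_6$, Galois descent identifies modules over $\bC((z))\rtimes H$ with representations of $\langle\iota\rangle$ over $\kappa$. There are therefore two simples, and $N^0_\p$ and $N_\p$ correspond to the trivial and the sign representation. The element $\iota$ acts by $-1$ on $\q/\q^2$. Hence the Koszul complex on $x,y$ shows that $\Ext^0,\Ext^1,\Ext^2$ have dimensions $1,0,1$ over $\kappa$ between a simple and itself, and dimensions $0,2,0$ between different simples. This proves (1) and (2).

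For (3), we may assume that $Q$ is a projective module. Multiplication by the $H$-invariant $z^6$ induces an endomorphism of $N$. This makes $N$ a finite free $\bC[[z^6]]$-module, and $R$ acts through $R/\p\subseteq\bC[[z^6]]$. Thus
\[
\dim_\kappa\Hom(Q,N)_\p=\dim_\bC\Hom(Q,N/z^6N).
\]
The module $N/z^6N$ has a submodule $\Ind_H^G(M\otimes\varepsilon_z\varepsilon_x)=E'$, generated by $z^3$, with quotient $E$. Since $[E']=[E]$, the result follows.
\end{proof}

\begin{thm}\label{thm: never simple}
There is no tilting complex $T$ over $\Lambda$ such that $\RHom_\Lambda(T,E)$ is a simple $\End_\Lambda(T)$-module.
\end{thm}
\begin{proof}
Suppose that $T$ exists. We may assume that it is basic. The algebra $\Lambda'=\End_\Lambda(T)$ is module-finite over $R$, and so is semiperfect. Let $e\in\Lambda'$ be the idempotent complementary to the simple module $\RHom(T,E)$, and let $Q$ be the corresponding summand of $T$, so that $\RHom(Q,E)=0$.

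The ring $\Lambda'/\Lambda'e\Lambda'$ is local, and its simple module has no self-extensions because $E$ is spherical. Its radical is therefore equal to its square, and so is zero by Nakayama's lemma. In particular $(\Lambda'/\Lambda'e\Lambda')_\p=0$, and hence
\begin{equation}
e\text{ annihilates no non-zero $\Lambda'_\p$-module}.\label{eqn: sincere}
\end{equation}

The tilting complex $T_\p$ identifies $\scrD_\p$ with the corresponding category for $\Lambda'_\p$. As $K_0(\scrD_\p)$ has rank two, $\Lambda'_\p$ has two simples $s_1,s_2$, which we view as objects of $\scrD_\p$. Write
\[
[N_\p]=m_1[s_1]+m_2[s_2].
\]
By \eqref{eqn: sincere}, both $\chi_\p(Q_\p,s_1)$ and $\chi_\p(Q_\p,s_2)$ are positive. On the other hand $\chi_\p(Q_\p,N_\p)=0$ by \ref{lem: generic point}(3). Since $[N_\p]\neq0$, it follows that $m_1m_2<0$.

By the $2$-CY property, $\Ext^i(s_1,s_2)=0$ for $i\neq1$, and $\Ext^1(s_1,s_2)$ is dual to $\Ext^1(s_2,s_1)$. If these groups vanished, $\scrD_\p$ would be the orthogonal sum of two non-zero subcategories, contrary to \ref{lem: generic point}(1). Hence $\chi_\p(s_1,s_2)<0$, which by \ref{lem: generic point}(2) says that $\lambda(s_1)\lambda(s_2)<0$.

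Consequently $m_1\lambda(s_1)$ and $m_2\lambda(s_2)$ are non-zero integers of the same sign. Their sum is $\lambda(N_\p)=1$, which is impossible.
\end{proof}

\subsection{The Family}
Again let $\iota=\diag(-1,-1,1)$, and set $K=\langle\iota\rangle\times\mu_3$. This group preserves every line $\ell$ in the plane $z=0$. For each such line, set
\[
B_\ell=\Ind_K^G(M_\ell\otimes\varepsilon_x).
\]

\begin{lem}\label{lem: quotient family}
The modules $B_\ell$ form a family in $\scrC$ over $\bP^1$, and $\chi(g,B_\ell)\neq0$ for some $g\in\scrC$. If $\ell$ and $\ell'$ lie in different $G$-orbits, then $\RHom(B_\ell,B_{\ell'})=0$.
\end{lem}
\begin{proof}
As $\varepsilon_x(\iota)=-1$, the module $B_\ell$ has no invariants. The $B_\ell$ are the fibres of a vector bundle on $\bP^1$ with an action of $\Lambda$, and every object of $\scrD$ is perfect, so they form a family. The last statement follows from \ref{lem: orthogonal}.

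Let $\rho$ be an irreducible representation. Since $\bigwedge^2W\cong W^*$ and $\bigwedge^3W$ is trivial, the Koszul resolution shows that $\chi(\rho,B_\ell)$ is the multiplicity of $\rho$ in the virtual representation $B_\ell\otimes(W-W^*)$. Let $\omega\in\mu_3$ be a generator. The element $\iota\omega$ is conjugate to no other element of $K$, and its trace on $M_\ell\otimes\varepsilon_x$ is $-(1-\omega+\omega^2)\neq0$. So its trace on $B_\ell$ is non-zero. Its trace on $W-W^*$ is $\omega^2-\omega\neq0$. Thus $B_\ell\otimes(W-W^*)$ is non-zero of dimension zero, and so involves some non-trivial $\rho$. Take $g=\rho$.
\end{proof}

\section{An Isolated Singularity}\label{sec: isolated}

The singularities in \S\ref{sec: quotient} are not isolated. This section constructs the setting (3), which shows that this is not the cause of the disconnectedness. Set
\[
A=\bC[[x_1,x_2,x_3,x_4,t]]\big/(x_1x_4-x_2x_3,\ \ t^2+x_1^4-x_2^2-x_3^2-x_4^2).
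\]
In this section $\iota$ is the involution $x_i\mapsto-x_i$, $t\mapsto t$, and $\gamma$ is complex conjugation of coefficients. They commute. The involution $\iota$ fixes only the closed point, and it preserves the residue volume form, so $R=A^\iota$ is Gorenstein.

\subsection{The Resolution}
Let $S$ be the blowup of the smooth quadric $t^2=x_2^2+x_3^2+x_4^2$ in $\bP^3$ at the four points $x_4=x_2x_3=0$. Write $e_1,\hdots,e_4$ for the exceptional curves, $f_1,f_2$ for the classes of the two rulings, and $C$ for the strict transform of the conic $x_4=0$. Thus $C=f_1+f_2-\sum e_i$ is a $(-2)$-curve.

\begin{lem}\label{lem: Y}
The singularity $A$ is isolated, and it has a projective crepant resolution $Y$ with the following properties.
\begin{enumerate}
\item The exceptional locus is the surface $S$, and the normal bundle of $C$ in $Y$ is $\scrO(-1)^{\oplus2}$.
\item Both $\iota$ and $\gamma$ lift to $Y$ and preserve $C$. The involution $\iota$ has two fixed points on $C$, and $\gamma$ exchanges them.
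\item With a suitable numbering, $\iota$ exchanges the two members of each of the pairs $\{e_1,e_2\}$, $\{e_3,e_4\}$ and $\{f_1,f_2\}$, and $\gamma$ preserves each pair.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\bar Y$ be the blowup of the closed point. Its exceptional divisor is the intersection of quadrics
\[
\bar S=\{x_1x_4=x_2x_3,\ \ t^2=x_2^2+x_3^2+x_4^2\}\subset\bP^4,
\]
and the blowup is crepant by adjunction. In the chart $(x_1,x_2,x_3,x_4,t)=(s,sa,sb,sab,su)$ it has equation
\begin{equation}
u^2+s^2=a^2+b^2+a^2b^2,\label{eqn: node}
\end{equation}
and $\bar S$ is given by $s=0$. So $\bar S$ is a double cover of $\bP^1\times\bP^1$, branched along the $(2,2)$-curve $a^2+b^2+a^2b^2=0$. This curve has a node at the origin, and no other singular point. Hence $\bar S$ has a single node. Projection from it eliminates $x_1=x_2x_3/x_4$, and identifies the minimal resolution of $\bar S$ with $S$, and the exceptional curve with $C$.

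As $\bar S$ is Cartier, $\bar Y$ is regular at the smooth points of $\bar S$, and by \eqref{eqn: node} it has an ordinary double point at the node. Since $\bar Y$ is proper over the local ring $A$, this is its only singular point. In particular $A$ is isolated.

The two small resolutions of $\bar Y$, in the category of algebraic spaces, correspond to the two rulings of the quadric $u^2+s^2=a^2+b^2$. Let $Y$ be the one whose exceptional curve has coordinate
\[
w=\frac{u+\mathrm{i}s}{a+\mathrm{i}b}=\frac{a-\mathrm{i}b}{u-\mathrm{i}s}.
\]
The divisor $s=0$ in $Y$ is the minimal resolution $S$, so the exceptional curve is $C$, and (1) follows. Now $\iota$ negates $s$ and $u$, and fixes $a$ and $b$, so it sends $w$ to $-w$. Also $\gamma$ sends $w$ to $1/w$. Both therefore preserve the chosen ruling and lift to $Y$, and (2) follows.

On the quadric in $\bP^3$, the involution $\iota$ acts as the reflection $t\mapsto-t$. This exchanges the two rulings, and exchanges the four points in pairs. The four points are real, which gives (3).

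Finally, the normal bundle of $S$ is $\omega_S$, and $\mathrm{H}^2(S,\omega_S^{-k})=0$ for all $k>0$. So an ample line bundle on $S$ extends to the formal neighbourhood of $S$, and $Y$ is projective over $A$ by Grothendieck's existence theorem \cite[V.6]{K}.
\end{proof}

Since $\iota$ preserves a volume form and acts freely off $S$, its fixed locus in $Y$ is a smooth curve contained in $S$. Thus $Y/\iota$ has transversal $A_1$ singularities along a smooth curve. Blowing up this curve gives a projective crepant resolution $X\to\Spec R$, and by \cite{BKR} there is an equivalence
\[
\Db(\coh X)\simeq\Db(\coh[Y/\iota])
\]
under which $\mathbf{R}f_*$ becomes $\mathbf{R}\Gamma(Y,-)^\iota$. We use this to view $\scrD$ as the $\iota$-equivariant complexes on $Y$ supported on $S$.

\subsection{A Tilting Bundle}
The surface $S$ is a weak del Pezzo surface of degree four. Its negative curves are $C$ and the twelve $(-1)$-curves $e_i$ and $f_j-e_i$, and these generate its cone of curves. The blowup formula gives the full exceptional collection consisting of $\scrO$, the $\scrO(e_i)$, the $\scrO(f_j)$ and $\scrO(f_1+f_2)$. Tensoring the last member by $\omega_S$ and moving it to the front gives the full exceptional collection
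\begin{equation}
\scrO(-C),\quad\scrO,\quad\scrO(e_1),\hdots,\scrO(e_4),\quad\scrO(f_1),\scrO(f_2).\label{eqn: collection}
\end{equation}
This is not strong, since $\mathrm{H}^1(\scrO(C))\cong\mathrm{H}^1(\scrO_C(-2))=\bC$. As in \cite{HP}, we correct it using the non-split extension
\[
0\to\scrO\to\scrU\to\scrO(-C)\to0.
\]
This remains non-split on $C$, so $\scrU|_C\cong\scrO_C(1)^{\oplus2}$. Set $\scrV=\scrO\oplus\scrU\oplus\bigoplus_i\scrO(e_i)\oplus\bigoplus_j\scrO(f_j)$.

\begin{lem}\label{lem: vanishing}
$\Ext^m_S(\scrV,\scrV\otimes\omega_S^{-k})=0$ for all $m>0$ and all $k\geq0$.
\end{lem}
\begin{proof}
Let $\scrO(D)=L^{-1}\otimes L'$, where $L,L'$ belong to \eqref{eqn: collection}. We claim that $\scrO(D-kK_S)$ has no higher cohomology unless $D=C$. The degrees of the bundles on the negative curves are as follows.
\[
\begin{array}{lcccc}
\toprule
&\scrO(-C)&\scrO&\scrO(e_l)&\scrO(f_l)\\
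\midrule
C&2&0&1&1\\
e_i&-1&0&-\delta_{il}&0\\
f_j-e_i&0&0&\delta_{il}&1-\delta_{jl}\\
\bottomrule
\end{array}
\]
Suppose that $D\neq C$. Then $D$ has degree at least $-1$ on every negative curve, and if $D\cdot C=-1$ then $D\cdot e_i\geq0$ for all $i$. Put $D'=D-\frac12C$ if $D\cdot C=-1$, and $D'=D$ otherwise. It follows that $D'-K_S$ is nef.

If $k\geq1$, then $D'-(k+1)K_S$ is nef and big, and the claim follows by Kawamata--Viehweg vanishing. If $k=0$, then the claim holds by exceptionality, and the mutual orthogonality of the $\scrO(e_i)$ and of the $\scrO(f_j)$, unless $D$ is one of $e_i$, $f_j$, $f_j-e_i$, $C+e_i$ or $C+f_j$. In these cases $D'$ is effective, so $D'-K_S$ is nef and big, and the same vanishing theorem applies.

For $D=C$, consider the sequence
\[
0\to\scrO(-kK_S)\to\scrO(C-kK_S)\to\scrO_C(-2)\to0.
\]
The middle term has $\mathrm{H}^2=0$ and $\mathrm{H}^1=\bC$. The latter is spanned by the product of the class of $\scrU$ with any section of $\omega_S^{-k}$ that does not vanish along $C$. Hence the connecting map $\Hom(\scrO,\omega_S^{-k})\to\Ext^1(\scrO(-C),\omega_S^{-k})$ is surjective, and so $\Ext^{m}(\scrU,\omega_S^{-k})=0$ for $m>0$. Together with the claim, this proves the result.
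\end{proof}

\begin{prop}\label{prop: tilting}
The stack $[Y/\iota]$ has a tilting bundle with the structure sheaf as a summand, for which $\gamma$ is an invisible symmetry.
\end{prop}
\begin{proof}
By \ref{lem: vanishing}, each summand of $\scrV$ lifts to the formal neighbourhood of $S$, uniquely up to isomorphism, and so lifts to $Y$. Write $\scrV_Y$ for the sum of the lifts. By the theorem on formal functions $\scrV_Y$ has no higher self-extensions. Further, $\End(\scrV_Y)$ is complete for the filtration by order of vanishing along $S$, with associated graded ring $\bigoplus_{k\geq0}\Hom_S(\scrV,\scrV\otimes\omega_S^{-k})$. By \ref{lem: vanishing}, this is the endomorphism ring of a tilting bundle on the smooth total space of $\omega_S$, and so has finite global dimension. Hence so does $\End(\scrV_Y)$.

Consequently each closed point $p\in Y$ gives a triangle $b\to\scrO_p\to n$ of bounded complexes supported on $S$, where $b\in\mathrm{thick}(\scrV_Y)$ and $\RHom(\scrV_Y,n)=0$. By Serre duality $\Hom(n,b[1])\cong\Hom(b,n[2])^*=0$, so the triangle splits. As $\scrO_p$ is indecomposable and $\Hom(\scrV_Y,\scrO_p)\neq0$, necessarily $n=0$. Thus $\mathrm{thick}(\scrV_Y)$ contains every $\scrO_p$, so its orthogonal is zero, and $\scrV_Y$ is tilting.

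By \ref{lem: Y}(3) and the uniqueness of lifts, both $\iota$ and $\gamma$ fix $\scrV_Y$ up to isomorphism. So the induced equivariant bundle $\scrV_Y\oplus\iota^*\scrV_Y$ is tilting on $[Y/\iota]$, has the structure sheaf as a summand, and is fixed by $\gamma$. In particular $\gamma$ preserves the standard heart.

By d\'evissage, $K_0(\scrD)=K_0([S/\iota])$. Since $\iota$ preserves the blocks of \eqref{eqn: collection}, by \cite{E} this group is generated by the bundles $\scrO(-C)$ and $\scrO$ with their natural linearisations, their twists by the sign character $\sgn$, and the bundles induced from $\scrO(e_1)$, $\scrO(e_3)$ and $\scrO(f_1)$. All seven are fixed by $\gamma$.
\end{proof}

\subsection{The Spherical Module and the Family}
The line bundle $\scrO_C(-1)$ has two $\iota$-linearisations, which differ by $\sgn$. Choose one, and let $E=\scrO_C(-1)[1]\in\scrD$.

\begin{prop}\label{prop: isolated E}
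The object $E$ is a spherical module in $\scrC$, and $\RHom(E,\gamma E)=0$.
\end{prop}
\begin{proof}
Since $\scrO_C(-1)$ has no cohomology, $E\in\scrC$. The bundle $\scrV|_C$ is a sum of copies of $\scrO_C$ and $\scrO_C(1)$, so $\RHom_Y(\scrV_Y,E)$ lives in degree zero, and $E$ is a module.

By \ref{lem: Y}(1), $\RHom_Y(E,E)\cong\bC\oplus\bC[-3]$. The involution $\iota$ acts trivially on this, since it preserves the volume form. Hence $E$ is spherical in $\scrD$, and $\RHom(E,E\otimes\sgn)=0$.

A linearisation of $\scrO_C(-1)$ acts with opposite signs on the fibres over the two fixed points of $C$. By \ref{lem: Y}(2), $\gamma$ exchanges these points, and so $\gamma E\cong E\otimes\sgn$.
\end{proof}

Let $\Delta\subset S$ be a component of the fixed curve of $\iota$, and for $p\in\Delta$ set $B_p=\scrO_p\otimes\sgn$.

\begin{lem}\label{lem: isolated family}
The $B_p$ form a family of pairwise orthogonal modules in $\scrC$, and $\chi(g,B_p)\neq0$ for some $g\in\scrC$.
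\end{lem}
\begin{proof}
Only the last statement needs proof. Take $g=\scrO_S\otimes\sgn$, which lies in $\scrC$ since $\mathbf{R}\Gamma(\scrO_S)=\bC$. The invariant tangent direction at $p$ is tangent to $\Delta\subset S$, so $\iota$ acts by $-1$ on the normal line to $S$. The resolution $\scrO_Y(-S)\to\scrO_Y$ of $\scrO_S$ then gives $\RHom(g,B_p)=\bC$.
\end{proof}

\section{Main Results and Corollaries}\label{sec: main}

This section assembles the above. Consider any one of the settings (1)--(3) of \S\ref{sec: setting}, let $E$ be as in \ref{prop: quotient E} or \ref{prop: isolated E}, and let $\scrT$ be either $\scrC$ or $\scrD$.

\subsection{Main Results}

\begin{thm}\label{thm: stab}
The spherical module $E$ is not simple in any reachable heart, and the components $T_E^n(\Stab^\circ\scrT)$, with $n\in\bZ$, are pairwise distinct. In particular, $\Stab\scrT$ has infinitely many connected components.
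\end{thm}
\begin{proof}
There is an invisible symmetry $\gamma$ by \ref{lem: symmetry} and \ref{prop: tilting}, and $\gamma E\not\cong E$ by \ref{prop: quotient E} and \ref{prop: isolated E}. Now apply \ref{prop: criterion}.
\end{proof}

\begin{thm}\label{thm: no heart}
There is an object $a\in\scrC$, with $\Hom(a,a[i])=0$ for all $i<0$, which lies in no heart in $\scrT$.
\end{thm}
\begin{proof}
Choose two orthogonal members $B_p$ and $B_q$ of the family in \ref{lem: quotient family} or \ref{lem: isolated family}, and set $a=B_p\oplus B_q[4]$. Since $B_p$ and $B_q$ are modules, $a$ has no negative Exts. By \ref{lem: family} it lies in no heart.
\end{proof}

\subsection{Corollaries}

\begin{cor}\label{cor: last}
The following statements hold.
\begin{enumerate}
\item The twist $T_E$ commutes with $\mathbf{R}f_*$, but no non-zero power of $T_E$ is a composition of equivalences given by two-term tilting complexes, their inverses, and shifts.
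\item The semibrick $E\oplus\gamma E$ is contained in no simple minded collection of $\scrT$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) The first claim holds since $\mathbf{R}f_*E=0$. A two-term tilting complex over a module-finite $R$-algebra changes the heart of finite length modules by a single tilt, up to shift, and the new heart again has finite length. So any composition of the stated kind, and also its inverse, takes $\scrH$ to a reachable heart. Now apply \ref{prop: criterion}(2).

\noindent
(2) The sum is a semibrick by \ref{prop: quotient E} and \ref{prop: isolated E}. The members of a simple minded collection are the simples of a finite length heart, so their classes are linearly independent. But $[E]=[\gamma E]$.
\end{proof}

\subsection{Further Remarks}\label{sec: remarks}
In the tetrahedral case, $G$ has three irreducible representations of dimension three. The full subquiver of the McKay quiver on these is the Markov quiver, namely an oriented triangle with all arrows doubled, and $E$ and $\gamma E$ are uniserial modules that visit each vertex once. They should be compared to the exceptional modules over Bondal's quiver \cite{Ku}, and to the uniserial modules in \cite[\S4]{D}.

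Our examples are sporadic, and three questions are left open. First, we do not know whether \ref{thm: never simple} holds in the setting (3), as its proof uses a curve of singularities. Second, we do not know whether the spherical objects in these examples fall into finitely many orbits under the autoequivalence group. Third, we have no example in which $R$ is toric, or is the anticanonical cone over a smooth del Pezzo surface. Nothing above rules out that, for those singularities, every spherical object is simple in some reachable heart.

\end{document}
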